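# SEMISTABLE ELLIPTIC CURVES OVER $\mathbb{Q}(\boldsymbol\mu_p)$ AND POINTS OF ORDER $p$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Mazur [Ma1] proved that an elliptic curve over $\mathbb Q$ has no rational point of prime order $p\ge 11$, and Merel [Me1] bounded $p$ over number fields of any given degree $d$. Estimates such as Oesterlé's $p\le(1+3^{d/2})^2$ (see [DKSS]) say nothing when $d$ is comparable with $p$. The most natural field of that size is $K=\mathbb Q(\boldsymbol\mu_p)$, which the Weil pairing places in every $p$-division field. Points of order $p$ do occur over $K$, for instance when $p=163$.

The study of $K$-rational points on modular curves of level $p$ was begun by Merel [Me2]. With the help of Kowalski and Michel, he showed for almost all $p$ that an elliptic curve over $K$ with a rational subgroup of order $p$ has potentially good reduction at the prime $\mathfrak p$ over $p$. For curves with good reduction, he gave a criterion to be tested one prime at a time. Here we settle the question of $p$-torsion on semistable curves over $K$ for all large $p$.

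**Theorem 1.1.** *Let $p>1000$ be prime and let $E$ be an elliptic curve over $K=\mathbb Q(\boldsymbol\mu_p)$ with a $K$-rational point of order $p$. Then $E$ has additive, potentially supersingular reduction at $\mathfrak p$. In particular, no semistable elliptic curve over $K$ has a rational point of order $p$.*

The following consequences need no hypothesis on the reduction.

**Corollary 1.2.** *If $p>1000$, no elliptic curve over a subfield of $K$ of degree at most $(p-1)/6$ has a rational point of order $p$.*

**Corollary 1.3.** *If $p>1000$ and $E/K$ has a rational point of order $p$, then the torsion subgroup of $E(K)$ has order $p$, $2p$, $3p$ or $4p$.*

Our proof follows the formal immersion method of Mazur [Ma2], in the $p$-adic language of Coleman [Co]. The idea of applying it over $K$, one Galois character at a time, by means of Kato's theorem [Ka], is Merel's [Me2]. It requires differentials whose logarithms kill a given eigenspace of the Mordell–Weil group and which do not vanish modulo $p$ at a given point. Away from the cusps, $q$-expansions do not provide them. Our main task is to construct such differentials for every non-trivial character and every ordinary point.

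In section 2, we recall the link found by Borisov and Gunnells [BG] between products of Eisenstein series of weight 1 and forms of analytic rank zero. In section 3, we assemble these products into cusp forms, using elliptic Dedekind sums of the kind studied by Sczech [Sc]. Modulo $p$, the values of our forms at $(E,Q)$ are differences of values of a single elliptic function at the multiples of $Q$. This allows us to prove their non-vanishing in section 4 by counting zeros and poles. Theorem 1.1 is proved in section 5. The corollaries and some examples are in section 6.

Merel asked in particular whether all of $E[p]$ can be rational over $K$ when $p>5$. This was ruled out for $p<1000$ by Halberstadt, Merel, Stein and Rebolledo ([Me2], [MS], [Re]), and the remaining primes are covered by Corollary 1.3. Theorem 1.1 needs only one rational point of order $p$. In that direction, Kamienny and Newman [KN] treated the real subfield of $\mathbb Q(\boldsymbol\mu_{13})$.

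We expect that no elliptic curve over $K$ has a point of order $p$ once $p>163$. We have not been able to exclude the additive, potentially supersingular curves, and that case remains open.

## 2. Controlling the Mordell–Weil group

Let $p\geq5$ be prime. For $E=\mathbb C/\Lambda$ and $z\ne0$ in $E$, let $Z(z)$ be the value at $s=0$ of the continuation of
$$\sum_{\lambda\in\Lambda}(z+\lambda)^{-1}|z+\lambda|^{-s}.$$
It is the Weierstrass zeta function, less the $\mathbb R$-linear function needed to make it periodic. We identify $Z(z)$ with the invariant differential $Z(z)\,dz$, and write $Z'$ for the same object on a curve $E'$. The first three properties below are classical ([We], [Ka, §3]). For the last, see [BG, §3] and [KR, Thm. 2.8].

- **(Z1)** $Z$ is odd. For an isogeny $\varphi:E\to E'$, we have $\sum_{T\in\ker\varphi}Z(z+T)=\varphi^*Z'(\varphi z)$. In particular, $\sum_{T\in E[n]}Z(z+T)=nZ(nz)$.

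- **(Z2)** For $T\in E[M]$, the difference $Z_T(z)=Z(z+T)-Z(z)$ equals $\frac1M\,d\log f$, where $f$ has divisor $M(-T)-M(0)$. So $Z_T$ is defined over any base on which $M$ is invertible. If $T\neq0$, it has simple poles at $-T$ and $0$, with residues $1$ and $-1$. Its derivative is $\wp(z)-\wp(z+T)$.

- **(Z3)** The value of $Z$ at a non-zero torsion point is a modular form of weight 1 defined over $\mathbb Q$. On the Tate curve $\mathbb G_m/q^{\mathbb Z}$, at $t=q^\alpha\xi$ with $0\le\alpha<1$ and $\xi$ a root of unity, it is the following multiple of $dt/t$:
$$\alpha-\frac12-\sum_{i\ge0}\frac{q^it}{1-q^it}+\sum_{i\ge1}\frac{q^it^{-1}}{1-q^it^{-1}}.$$
If $\alpha\ne0$, the constant term therefore depends only on $\alpha$.

- **(Z4)** If $a,b,c$ are non-zero torsion points with $a+b+c=0$, then $Z(a)Z(b)+Z(b)Z(c)+Z(c)Z(a)$ is orthogonal to all cusp forms.

Let $X(p)$ be the complete modular curve over $\mathbb Q$ for elliptic curves with a basis of $E[p]$. It has $p-1$ geometric components. We identify cusp forms of weight 2 with holomorphic differentials. For such a differential $\eta$ on any curve, $\log_\eta$ denotes the corresponding $p$-adic logarithm on $\operatorname{Pic}^0$.

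The next statement is a version for $X(p)$ of one inclusion in the main theorem of [BG]. Compare also [Ka, §4].

**Proposition 2.1.** *Let $\eta$ be a cusp form of weight 2 on $X(p)$, defined over $\mathbb Q$. Suppose that, up to a form orthogonal to all cusp forms, $\eta$ is a linear combination of products $Z(u)Z(v)$ in which $(u,v)$ is a basis of $E[p]$. Then $\log_\eta$ vanishes on $\operatorname{Pic}^0(X(p))(\mathbb Q)$.*

*Proof.* For $p\nmid n$, let $\mathbf T_n$ send $(E,u,v)$ to the sum of its quotients by the subgroups of order $n$. By Eichler–Shimura theory and Faltings' isogeny theorem, $\operatorname{Pic}^0(X(p))$ is $\mathbb Q$-isogenous to a product of abelian varieties $A_f$ attached to newforms. The eigenvalues of $\mathbf T_n$ on the differentials coming from $A_f$ are the conjugates of $a_n(f)$, and distinct eigenspaces are orthogonal. The vanishing of $L(f,1)$ depends only on the conjugacy class of $f$ [Sh]. If $L(f,1)\ne0$, then $A_f(\mathbb Q)$ is finite [Ka, Cor. 14.3]. It therefore suffices to show that $Z(u)Z(v)$ is orthogonal to every eigenform $h$ whose newform $f$ has $L(f,1)=0$.

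On a component $\Gamma(p)\backslash\mathfrak H$, write $u=(a\tau+b)/p$ and $v=(c\tau+d)/p$. Let $Z_s$ be the series defining $Z$, multiplied by $(\operatorname{Im}\tau)^{s/2}$. According to [KR, Prop. 2.5], for large real $s$ the Petersson product of $h$ with $Z_s(u)Z_s(v)$ on this component is
$$C(s)\sum_A(\det A)^{-1-s}\int_{A^{-1}(0,\,i\infty)}h .$$
Here $C(s)$ is holomorphic for $\operatorname{Re}s>-1$ and independent of the component. The sum is over integral matrices $A$ of positive determinant whose rows are congruent modulo $p$ to $(a,b)$ and $(c,d)$, in either order, taken modulo right multiplication by $\Gamma(p)$.

If $\det A=n$ and $\tau'=A\tau$, then $A$ gives an isogeny of degree $n$ from $\mathbb C/(\mathbb Z\tau'+\mathbb Z)$ to $E$, carrying $(\tau'/p,1/p)$ to $(u,v)$ or $(v,u)$. As the component varies, each subgroup of order $n$ occurs once as the kernel for each of the two orderings. Let $\gamma$ be the sum of the two paths on $X(p)$ described by these source curves and their ordered bases as $\tau'$ runs along the imaginary axis. The full Petersson product is then
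$$C(s)\sum_{p\nmid n}n^{-1-s}\int_\gamma \mathbf T_nh=C(s)\,(1-a_p(f)p^{-1-s})\,L(f,1+s)\int_\gamma h .$$
Continuation to $s=0$ proves our claim. □

For $p\nmid n$, put
$$\Theta_n(z,w)=\frac1n\sum_{T\in E[n]}Z(z+T)\,Z(w+T).$$
If $(z,w)$ is a basis of $E[p]$, this is a form of weight 2 on $X(p)$, defined over $\mathbb Q$.

**Corollary 2.2.** *If a rational linear combination $\eta$ of such forms $\Theta_n(z,w)$ is cuspidal, then $\log_\eta$ vanishes on $\operatorname{Pic}^0(X(p))(\mathbb Q)$.*

*Proof.* Apply (Z4) to $z+T$, $-w-T$ and $w-z$, and sum over $T$ using (Z1). Up to a form orthogonal to cusp forms, $\Theta_n(z,w)$ equals $Z(w-z)Z(nz)-Z(w-z)Z(nw)$. Both $(w-z,nz)$ and $(w-z,nw)$ are bases. □

## 3. Construction of cusp forms

Fix a primitive $p^{\rm th}$ root of unity $\zeta$. Set $\mathcal O=\mathbb Z_p[\zeta]$ and $\Delta=\operatorname{Gal}(K/\mathbb Q)=\operatorname{Gal}(K_{\mathfrak p}/\mathbb Q_p)$, with $\sigma_a(\zeta)=\zeta^a$. Choose $\pi\in\mathcal O$ with $\pi^{p-1}=-p$ and $\pi\equiv\zeta-1\bmod \pi^2$. Then $\sigma_a\pi=\omega(a)\pi$, where $\omega$ is the Teichmüller character. Write $e_\kappa\in\mathbb Z_p[\Delta]$ for the projector of $K_{\mathfrak p}$ onto its $\omega^\kappa$-eigenspace $\mathbb Q_p\pi^\kappa$.

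Let $X/\mathbb Q$ be the model of $X_1(p)$ that classifies pairs $(E',\iota)$, where $\iota:\boldsymbol\mu_p\hookrightarrow E'$, and let $J$ be its Jacobian. The same moduli problem defines a smooth, non-proper model $\mathcal X/\mathbb Z_p$ (see [DI, §9]). Its special fiber consists of ordinary points and of the images of the cusp $\infty$ under the diamond operators. The completion along $\infty$ is $\mathbb Z_p[[q]]$. The complement $\mathcal Y$ of the cusps is étale over the moduli stack of elliptic curves.

Over $\mathcal Y$, put $E=E'/\iota(\boldsymbol\mu_p)$. The dual isogeny $\varphi:E\to E'$ is étale, and Cartier duality gives a generator $Q$ of its kernel. In this way $\mathcal Y$ also classifies pairs $(E,Q)$ with $Q$ of order $p$ in every fiber. We identify the invariant differentials of $E$ and $E'$ by $\varphi^*$. To pass from weight 2 forms to differentials we use the Kodaira–Spencer map of $E'$, which is an isomorphism on $\mathcal Y$. It differs from that of $E$ by a constant factor.

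View $X_K$ as a curve over $\mathbb Q$. Writing points of $X(p)$ as $(E,x,Q)$, we identify $X_K$ with the quotient of $X(p)$ by $x\mapsto x+Q$, through the rule $\varphi(x)=\iota(\zeta)$. The automorphism $x\mapsto ax$ then induces $\sigma_a$.

We shall use two families of sums $\Psi$, labeled by pairs $(r,M)$ with $p\nmid M$. For $r=-1$, let
$$\Psi(z,w)=M\,\big(\Theta_M(z,w)+\Theta_M(-z,w)\big).$$
For $r=2$ and $M=2n$, let
$$\Psi(z,w)=M\,\big(\Theta_{2n}(z,w)-\Theta_n(z,2w)-\Theta_2(nz,w)+\Theta_1(nz,2w)\big).$$
By (Z1), we have $\Psi(z,w)=\sum_{S,T\in E[M]}m(S,T)\,Z(z+S)\,Z(w+T)$, with
$$m(S,T)=\begin{cases}[S=T]-[S=-T]&\text{if } r=-1,\\ [S=T]-[S=2T]-[T=nS]+[nS=0]\,[2T=0]&\text{if } r=2.\end{cases}$$
Here a bracket is 1 if its condition holds and 0 otherwise. These coefficients have the following properties.

- **(M1)** Let $C\subset E[M]$ be cyclic of order $M$ and let $B$ be a coset of $C$. Then $\sum_{S\in B}m(S,T)=0$ for $T\in C$, and $\sum_{T\in B}m(S,T)=0$ for $S\in C$.
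- **(M2)** $m(0,T)=0$ for all $T$.
- **(M3)** If $2T\ne0$, then $m(S,T)=[S=T]-[S=rT]$.

Only (M1) for $r=2$ needs comment. If $T\in C$, the first two brackets cancel in the sum over $B$. The other terms vanish unless $T\in C[2]=nC$, in which case $nS=T$ and $nS=0$ have equally many solutions in $B$. If $S\in C$, the first and third brackets cancel. The other terms vanish unless $S\in C[n]=2C$, in which case $2T=S$ and $2T=0$ have equally many solutions in $B$. Since every point of $E[M]$ lies in some $C$, all row and column sums of $m$ are zero.

For $\lambda,\delta\in\mathbb F_p^\times$, define a form on $X_K$ by

$$\Phi(\lambda,\delta)=\sum_{i\in\mathbb F_p}\Psi(\lambda x+iQ,\delta Q)=\sum_{S,T}m(S,T)\,Z'(\iota(\zeta^\lambda)+\varphi S)\,Z(\delta Q+T).\tag{3.1}$$

**Lemma 3.2.** *At each cusp, the constant term of $\Phi(\lambda,\delta)$ is independent of $\lambda$ or independent of $\delta$.*

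*Proof.* Both $E$ and $E'$ are Tate curves, and $\varphi$ identifies their subgroups $C=\boldsymbol\mu_M$. We apply the last assertion of (Z3).

Suppose $Q\in\boldsymbol\mu_p$. Then $\iota(\zeta)$ is not a root of unity on $E'$, so the constant term of $Z'(\iota(\zeta^\lambda)+\varphi S)$ depends on $S$ only through $S+C$. By (M1), the terms with $T\in C$ contribute zero. For $T\notin C$, the constant term of $Z(\delta Q+T)$ is independent of $\delta$.

Suppose $Q\notin\boldsymbol\mu_p$. Then the constant term of $Z(\delta Q+T)$ depends on $T$ only through $T+C$, so the terms with $S\in C$ contribute zero. Now $\iota(\zeta)$ is a root of unity on $E'$, so the remaining terms are independent of $\lambda$. □

Given $1\le k\le p-2$ and a function $b:\mathbb F_p^\times\to\mathbb Z$ of sum zero, put

$$\eta_{k,b}=\frac{\pi^{-k}}{p-1}\sum_{\lambda,\delta}\omega(\lambda)^{-k}\,b(\delta)\,\Phi(\lambda,\delta).\tag{3.3}$$

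**Proposition 3.4.** *The form $\eta=\eta_{k,b}$ is a holomorphic differential on $X$ defined over $\mathbb Q_p$, and $e_{-k}\log_\eta$ vanishes on $J(K)$.*

*Proof.* Both $\omega^{-k}$ and $b$ have sum zero, so $\pi^k\eta$ is a $\mathbb Z_p$-linear combination of the forms
$$\Phi(\lambda,\delta)-\Phi(\lambda,1)-\Phi(1,\delta)+\Phi(1,1).$$
These are cuspidal by Lemma 3.2. Since $\sigma_a\Phi(\lambda,\delta)=\Phi(a\lambda,\delta)$, the form $\eta$ is fixed by $\Delta$.

The Picard variety of the $\mathbb Q$-curve $X_K$ is the Weil restriction of $J_K$. Its group of rational points is $J(K)$, and its logarithms are the traces of those of $J_K$. Pulling divisors back to $X(p)$ and applying Corollary 2.2, we obtain for $a\in J(K)$
$$0=\operatorname{Tr}_{K_{\mathfrak p}/\mathbb Q_p}(\pi^k\log_\eta a)=(p-1)\,\pi^k\,e_{-k}\log_\eta a. \qquad\square$$

## 4. Reduction modulo $p$

Let $W_\kappa$ be the $\mathbb Z_p$-module of holomorphic differentials $\eta$ on $X_{\mathbb Q_p}$ that are regular on $\mathcal X$ and satisfy $e_\kappa\log_\eta J(K)=0$. It depends only on $\kappa$ modulo $p-1$ and is stable under the diamond operators.

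On the special fiber of $\mathcal Y$, there is a unique invariant differential $\nu$ on $E'$ with $\iota^*\nu=dt/t$. The image $\vartheta$ of $\nu^{2}$ under Kodaira–Spencer vanishes nowhere on that fiber and equals $dq/q$ near $\infty$. We use $\nu$ and $\varphi^*\nu$ to regard $Z'_T$, $Z_T$ and $\wp$ as functions, and denote the dual derivations by $D$. For $1\le k\le p-2$, set
$$F=D^{k-1}\wp\quad\text{on }E'.$$
Its only pole is at the origin and has order exactly $k+1$.

**Lemma 4.1.** *The differential $\eta_{k,b}$ lies in $W_{-k}$. Its reduction modulo $p$ is*
$$\Big(\sum_\delta b(\delta)\,g(\delta Q)\Big)\vartheta,\qquad g=\sum_{T\in E[M]}c(T)\,Z_T,$$
*where the coefficients $c(T)$ do not depend on $b$, and $k!\,c(T)=F(r\varphi T)-F(\varphi T)$ whenever $2T\ne0$.*

*Proof.* Because the row and column sums of $m$ vanish, (3.1) becomes
$$\Phi(\lambda,\delta)=\sum_T h_T(\iota(\zeta^\lambda))\,Z_T(\delta Q),\qquad h_T=\sum_S m(S,T)\,Z'_{\varphi S}.$$
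We work over the completed strict henselization $R$ of $\mathcal Y$ at a closed point of the special fiber. The section $\delta Q$ is disjoint from $E[M]$, so $Z_T(\delta Q)$ is integral. The residue of $h_T$ at the origin is $m(0,T)=0$, so $h_T$ is regular along the zero section.

The formal group of $E'$ is a $\mathbb Z_p$-module. By averaging, choose a parameter $z$ on it with $[\omega(\lambda)]^*z=\omega(\lambda)z$ for all $\lambda$. Then $z(\iota(\zeta))$ lies in the $\omega$-eigenspace $R\pi$ of $R\otimes\mathcal O$. It is a unit multiple of $\pi$, because $\iota$ is a closed immersion. After rescaling $z$, we have $z(\iota(\zeta^\lambda))=\omega(\lambda)\pi$.

The invariant differential equal to $dz$ at the origin lifts $\nu$. Since $[\omega(\lambda)]^*$ multiplies it by $\omega(\lambda)$, it has the form $(1+O(z^{p-1}))\,dz$. Dividing by this differential, expand $h_T=\sum_{j\ge0}c_jz^j$ in $R[[z]]$. Then
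$$\frac{\pi^{-k}}{p-1}\sum_\lambda\omega(\lambda)^{-k}h_T(\iota(\zeta^\lambda))=\sum_{i\ge0}(-p)^ic_{k+i(p-1)}\equiv c_k \bmod p.$$
Moreover $k!\,c_k=D^kh_T(0)$, as $k\le p-2$. We take $c(T)$ to be the reduction of $c_k$. Its value for $2T\neq0$ follows from (M3) and (Z2).

Thus $\eta_{k,b}$ is regular on $\mathcal Y$ and on the generic fiber. The rest of the smooth scheme $\mathcal X$ has codimension 2, so it is regular everywhere. Proposition 3.4 completes the proof. □

For the rest of the paper, apart from the examples, we assume that $p>1000$.

**Lemma 4.2.** *Let $E'$ be an elliptic curve over $\bar{\mathbb F}_p$ and let $1\le k\le p-2$.*

(i) *There are an even $M$ with $M^2<p-1$ and a point $T\in E'[M]$ such that $2T\ne0$ and $F(2T)\ne F(T)$.*

(ii) *If $k$ is even, there are an $M$ with $4M^2<p-2$ and a point $T\in E'[M]$ such that $2T\neq0$ and $F(-T)\ne F(T)$.*

*Proof.* For $M<p$, the number of points of exact order $M$ is $M^2\prod_{\ell\mid M}(1-\ell^{-2})$, which exceeds $3M^2/5$.

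(i) For even $M$, let $N(M)$ count the points outside $E'[2]$ that are killed by some even integer at most $M$. There are 3492 points of orders $4,6,\dots,30$ and 632 points of orders $3,5,\dots,15$. Hence $N(30)=4124>4\cdot32^2$. Since $3M^2/5>16M+16$ for $M\ge32$, induction gives $N(M)>4(M+2)^2$ for even $M$ with $30\le M<p$.

Take the largest even $M$ with $M^2<p-1$. Then $M\ge30$ and $N(M)>4(p-1)$. The function $F(2z)-F(z)$ has poles at the points of order 2 and degree at most $4(k+1)\le4(p-1)$. So it cannot vanish at all the points counted.

(ii) There are $1031>4\cdot16^2$ non-zero points of order at most 15, and $3M^2/5>8M+4$ for $M\ge16$. Take the largest $M$ with $4M^2<p-2$. Then $M\ge15$, and more than $4(M+1)^2\ge p-2$ non-zero points have order at most $M$. The odd function $F$ has degree at most $p-2$, so it is non-zero at one of them. That point does not have order 2. □

**Proposition 4.3.** *Let $y\in\mathcal X(\mathbb F_p)$ and $\kappa\not\equiv0\bmod p-1$.*

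(i) *Some element of $W_\kappa$ has a reduction that does not vanish at $y$.*

(ii) *If $\kappa$ is even, some element of $W_\kappa$ has a reduction with a simple zero at $y$.*

*Proof.* Choose $1\le k\le p-2$ with $k\equiv-\kappa \bmod p-1$. First suppose that $y=(E,Q)$ is not a cusp.

For (i), take $r=2$ and $M$ as in Lemma 4.2(i). Some $c(T)$ with $T\ne0$ is non-zero, so $g$ has a pole at $-T$. Its degree is at most $M^2<p-1$. Hence $g$ is not constant on the $p-1$ points $\delta Q$, and a suitable $\eta_{k,b}$ does not vanish at $y$.

For (ii), take $r=-1$ and $M$ as in Lemma 4.2(ii). Again $g$ has a simple pole, so $G=Dg$ is not zero. Deform $y$ over $\bar{\mathbb F}_p[\epsilon]/(\epsilon^2)$ by keeping $E$ constant and replacing $Q$ with $Q+\epsilon D$. This section still has order $p$. The differentials $Z_T$ remain constant, while the coefficients $c(T)$ and the normalization $\varphi^*\nu$ may vary. Therefore $g(\delta Q)$ deforms to
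$$g(\delta Q)+\epsilon\,\big(\delta\,G(\delta Q)+h(\delta Q)\big),$$
where $h$ is a linear combination of the $Z_T$ that does not depend on $\delta$.

If (ii) fails, there is a scalar $\mu$ such that, for every reduction $f\vartheta$ of an element of $W_\kappa$, the derivative of $f$ along this deformation is $\mu f(y)$. Apply this to all the $\eta_{k,b}$. For a function $H$ differing from $h-\mu g$ by a constant, we find
$$\delta\,G(\delta Q)+H(\delta Q)=0\qquad\text{for all }\delta\in\mathbb F_p^\times.$$
It follows that
$$G(w)G(w+Q)+G(w)H(w+Q)-H(w)G(w+Q)$$
vanishes at the $p-2$ points $w=\delta Q$ with $\delta\ne0,-1$. Its poles have order at most 2 and lie in $E[M]\cup(E[M]-Q)$. Since $4M^2<p-2$, it is identically zero.

Thus $U=-H/G$ satisfies $U(w+Q)=U(w)+1$. So $U$ is not constant and its set of poles is stable under translation by $Q$, whence $\deg U\ge p$. But $\deg U\le2M^2<p$, a contradiction.

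Now let $y$ be a cusp. Using a diamond operator, we may assume that $y=\infty$. Then $E'=\mathbb G_m/q^{\mathbb Z}$, $E=\mathbb G_m/q^{p\mathbb Z}$, the map $\varphi$ is the natural projection, and the multiples of $Q$ are the powers of $q$. Take $(r,M)=(2,4)$, and note that all $c(T)$ lie in $\bar{\mathbb F}_p[[q^{1/4}]]$. Choose an integer $\delta_0$ with $4\delta_0\equiv-1\bmod p$ and put
$$w_j=q^{\delta_0+j}\quad(j=1,2,3),\qquad T_\xi=q^{-\delta_0-1/4}\,\xi\in E[4]\quad(\xi\in\boldsymbol\mu_4).$$
Then $w_jT_\xi=q^{j-1/4}\xi$. For every other $T\in E[4]$, the exponent of $q$ in $w_jT$ is at distance more than $p/4-3$ from $p\mathbb Z$. By (Z3), each $Z_T(w_j)$ is therefore congruent modulo $q^4$ to a constant independent of $j$, except for the additional terms $-\sum_{d\ge1}(q^{j-1/4}\xi)^d$ when $T=T_\xi$.

Since $\varphi T_\xi=q^{-1/4}\xi$, the $q$-expansion of $\wp$ gives
$$k!\,c(T_\xi)=(-1)^k\xi^{-1}q^{1/4}+O(q^{1/2}).$$
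Hence there is a series $g_0$, independent of $j$, such that
$$g(w_j)=g_0-(-1)^k\frac4{k!}\,q^j+O(q^{j+1/4}).$$
The differentials $(g(w_1)-g(w_3))\,dq/q$ and $(g(w_2)-g(w_3))\,dq/q$ have orders 0 and 1 at $\infty$. This proves both assertions. □

## 5. The $p$-adic logarithm and the proof of Theorem 1.1

**Theorem 5.1.** *If a point $P\in X(K)$ extends to a point of $\mathcal X(\mathcal O)$, then $P\in X(\mathbb Q)$.*

*Proof.* Let $y\in\mathcal X(\mathbb F_p)$ be the reduction of $P$. Write the completed local ring at $y$ as $\mathbb Z_p[[t]]$ and put $\tau=t(P)\in\pi\mathcal O$. Translating $t$ by an element of $p\mathbb Z_p$, we arrange that $e_0\tau=0$. If $\tau=0$, then $P$ is fixed by $\Delta$ and we are done. Otherwise, $\kappa=\operatorname{ord}_\pi\tau$ is positive and not divisible by $p-1$.

For $\eta\in W_j$ with $j\not\equiv0\bmod p-1$, write
$$\eta=\sum_{n\ge1}a_nt^{n-1}dt,\qquad I(t)=\sum_{n\ge1}\frac{a_n}{n}t^n,\qquad a_n\in\mathbb Z_p.$$
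The Abel–Jacobi map based at $t=0$ extends from the smooth scheme $\mathcal X$ to the Néron model of $J$. It carries the residue disc of $y$ into the formal group, so $\log_\eta$ is given by $I$ on the whole disc. If $\sigma$ generates $\Delta$, the class of $\sigma P-P$ in $J(K)$ thus has logarithm $(\sigma-1)I(\tau)$. Since $\omega^j(\sigma)\ne1$, the definition of $W_j$ yields

$$e_jI(\tau)=0.\tag{5.2}$$

Suppose $\kappa\ge2$. By Proposition 4.3(i), choose $\eta\in W_\kappa$ with $a_1$ a unit. For $n\ge2$, we have $n-1\ge(p-1)\operatorname{ord}_pn$, so
$$\operatorname{ord}_\pi(\tau^n/n)\ge n\kappa-(n-1)>\kappa.$$
The projector $e_\kappa$ is the identity on $\pi^\kappa\mathcal O/\pi^{\kappa+1}\mathcal O$. Hence $e_\kappa I(\tau)\equiv a_1\tau\not\equiv0\bmod\pi^{\kappa+1}$, contrary to (5.2).

Suppose $\kappa=1$, and write $\tau=c\pi(1+u)$ with $c\in\mathbb Z_p^\times$ and $u\in\pi\mathcal O$. By Proposition 4.3(ii), choose $\eta\in W_2$ with $p\mid a_1$ and $a_2$ a unit. Only the terms $n=2$ and $n=p$ of $I(\tau)$ can be non-zero modulo $\pi^3$. As $(1+u)^p\equiv1\bmod\pi^p$, we get
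$$I(\tau)\equiv\tfrac12a_2c^2\pi^2-a_pc^p\pi \bmod \pi^3.$$
Thus $e_2I(\tau)\equiv\frac12a_2c^2\pi^2\not\equiv0\bmod\pi^3$, again contrary to (5.2). □

We also need a standard fact about formal groups.

**Lemma 5.3.** *Let $L/\mathbb Q_p$ be a finite extension of ramification index $e$ and let $E/L$ have good supersingular reduction. If $E(L)$ has a point of order $p$, then $e>p-1$. If it has a subgroup of order $p^2$, then $2e\ge p^2-1$.*

*Proof.* Let $v$ be the normalized valuation of $L$. All $p$-power torsion lies in the formal group. In $[p](z)=pz+\cdots$, the coefficient of $z^i$ is divisible by $p$ for $i<p$ and is a non-unit for $i=p$. If $z\neq0$ and $v(z)\ge e/(p-1)$, the term $pz$ has smaller valuation than all the others. So a rational point of order $p$ has $1\le v(z)<e/(p-1)$. For the second claim, the valuations of the non-zero roots of $[p^2](z)$ add up to $2e$, and each rational root contributes at least 1. □

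**Proof of Theorem 1.1.** Let $E_0/K$ have a rational point $Q_0$ of order $p$, and suppose that its reduction at $\mathfrak p$ is not potentially supersingular. Over a finite extension $L$ of $K_{\mathfrak p}$, the curve $E_0$ has good ordinary reduction or is a Tate curve. In either case it has a distinguished subgroup $C$ of order $p$, namely the $p$-torsion of its formal group, which is of multiplicative type.

If $Q_0\in C$, define $P\in X(K)$ by $E'=E_0$ and $\iota(\zeta)=Q_0$. If $Q_0\notin C$, define $P$ by $(E,Q)=(E_0,Q_0)$, so that $\iota(\boldsymbol\mu_p)$ is the image of $C$. In both cases, $\iota$ identifies $\boldsymbol\mu_p$ with the distinguished subgroup of $E'$. Hence $P$ extends to a point of $\mathcal X$ over the integers of $L$, and therefore over $\mathcal O$.

By Theorem 5.1, $P$ is a non-cuspidal point of $X(\mathbb Q)$. It gives an elliptic curve over $\mathbb Q$ with a rational point of order $p$, contradicting [Ma1]. So $E_0$ is potentially supersingular at $\mathfrak p$. Its reduction cannot be good, by Lemma 5.3 with $e=p-1$, and so it is additive. □

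## 6. Supersingular reduction

Since $p\ge5$, an elliptic curve with potentially good reduction over a $p$-adic field acquires good reduction over an extension of degree at most 6.

**Proof of Corollary 1.2.** Suppose $E$ has a rational point of order $p$ over a subfield of $K$ of degree $d$. It is potentially supersingular over $p$ by Theorem 1.1, so Lemma 5.3 gives $6d>p-1$. □

**Proof of Corollary 1.3.** By Theorem 1.1 and Lemma 5.3, a subgroup of order $p^2$ in $E(K)$ would force $12(p-1)\ge p^2-1$, which is false. Since the reduction at $\mathfrak p$ is additive, the torsion of order prime to $p$ embeds in the component group, which has order at most 4. □

The supersingular alternative does occur for smaller primes. For $p=11,19,43,67$ and $163$, there is an elliptic curve over $\mathbb Q$ with complex multiplication by the integers of $\mathbb Q(\sqrt{-p})$ and good reduction outside $p$ [Gr]. Galois acts on the kernel of $\sqrt{-p}$ by a character of order dividing $p-1$, unramified outside $p$ and $\infty$. That kernel is therefore generated by a point rational over $K$. Our argument does not reach such points: all multiples of $Q$ reduce to the origin, so the count of zeros in Proposition 4.3 is unavailable.

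Finally, Lemma 4.1 does not require $p$ to be large and can be tested by hand. Take $p=11$, $k=2$ and $(r,M)=(-1,3)$. By (Z3), the coefficients of $q$ in $-g(q^\delta)$ for $\delta=1,\dots,5$ are the reductions of
$$26/3,\quad 9,\quad 12,\quad -30,\quad -18 .$$
These are congruent to $5\delta^2$ modulo 11. A single character of $\mathbb F_{11}^\times$ appears, in agreement with the fact that $X_1(11)$ has genus 1.
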